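# Weight complex functors and realization functors need not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Bondarko's conjecture that every weight structure has a strong weight complex functor. Over every field we construct a Hom-finite triangulated category with a bounded weight structure, a bounded t-structure and a tilting object. It has no strong weight complex functor, has no realization functor, and is not the derived category of the endomorphism algebra of the tilting object. A second example shows that the higher octahedral axioms do not prevent these failures.

## 1. Introduction

Three basic questions concern the comparison of a triangulated category $\mathcal T$ with a category of complexes.

* **Weight complexes.** A weight structure with heart $\mathcal H$ gives a weak weight complex functor from $\mathcal T$ to a quotient $K_{\rm weak}(\mathcal H)$ of the homotopy category. Does it lift to an exact functor $\mathcal T\to K(\mathcal H)$? Bondarko conjectured that it does [Bon, Conj. 3.3.3]. Such a lift is called a *strong weight complex functor* [Sch, Def. 5.7].
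* **Realization.** If $\mathcal A$ is the heart of a t-structure, does its inclusion extend to an exact functor $D^b(\mathcal A)\to\mathcal T$? This problem goes back to [BBD, §3.1].
* **Tilting.** If $\mathcal T$ is idempotent complete and has a tilting object with endomorphism ring $\Lambda$, is $\mathcal T\simeq K^b(\operatorname{proj}\Lambda)$?

**Previous results.** The answers are positive when $\mathcal T$ has a suitable enhancement. For bounded weight structures, Bondarko treated differential graded categories [Bon, §6.3]. Schnürer, completing a sketch of Beilinson and Bondarko, treated categories with a filtered enhancement satisfying one extra axiom [Sch, Thm. 7.1]. Modoi obtained filtered enhancements from stable derivators [Mod], and Sosnilo treated stable ∞-categories [Sos, Cor. 3.5]. Realization functors are constructed from enhancements in [BBD, Bei, KV, PV, Vir]. The tilting theorem holds for algebraic and topological categories [Ric, Kel, SS]. Without an enhancement, the hereditary case is known [Hub].

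Triangulated categories without enhancements were found by Muro–Schwede–Strickland [MSS] and Rizzardo–Van den Bergh [RV]. Recent examples are due to Díaz Cabrera–Muro [DM] with He–Le [HL], and to Zhang [Zha]. To my knowledge these examples leave all three questions open. We answer all three negatively.

**Theorem A.** *Let $k$ be any field. There are a finite-dimensional $k$-algebra $\Lambda$ of finite global dimension and a $k$-linear, Hom-finite, idempotent complete triangulated category $\mathcal T$ with the following properties.*

1. *$\mathcal T$ has a bounded t-structure with heart $\operatorname{mod}\Lambda$ and a bounded weight structure with heart $\operatorname{proj}\Lambda$. For all modules $M,N$ and all $i\in\mathbb Z$, we have $\mathcal T(M,\Sigma^iN)=\operatorname{Ext}^i_\Lambda(M,N)$. In particular, $\Lambda$ is a tilting object.*
2. *No exact functor $\mathcal T\to K(\operatorname{proj}\Lambda)$ restricts to the inclusion on $\operatorname{proj}\Lambda$. Hence there is no strong weight complex functor.*
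3. *No exact functor $D^b(\operatorname{mod}\Lambda)\to\mathcal T$ restricts to the inclusion on $\operatorname{proj}\Lambda$. Hence there is no realization functor.*
4. *$\mathcal T$ has no filtered enhancement, and it has no fully faithful exact functor to the homotopy category of a stable ∞-category. In particular, it is not triangle equivalent to $D^b(\operatorname{mod}\Lambda)$.*
5. *$\mathcal T$ is the category of compact objects in a compactly generated triangulated category.*

Here "restricts to" is meant up to natural isomorphism, and functors need not be $k$-linear. By (4) and (5), a triangulated category with coproducts and a compact tilting generator need not be a derived category.

One might hope to repair these failures with the higher octahedral axioms of Künzer and Maltsiniotis [Kün, Mal]. We use the terminology of [Bal, §5]. It was shown recently that Verdier's octahedral axiom is independent of the other axioms [CILLSZ].

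**Theorem B.**

1. *There are an artinian ring $\Lambda$ of finite global dimension and an idempotent complete category $\mathcal T$ with a triangulation of infinite order that satisfy (1)–(5) of Theorem A.*
2. *Over every field there is a triangulated category whose triangulation does not extend to one of order 6.*

**Theorem C.** *For every prime $p$ there is a triangulated category with an object $P$ such that $p$ does not annihilate the cone of $p\cdot\mathrm{id}_P$.*

For odd $p$ this cannot happen in an algebraic or topological triangulated category [Schw], and I know of no earlier example.

**The idea.** Let $R=\mathbb F_p[x]/(x^2)$. In $K^b(\operatorname{proj}R)$, the cone $X$ of $x\colon R\to R$ has endomorphism ring $\mathbb F_p[z]/(z^2)$. We alter the category so that this ring becomes $\mathbb Z/p^2$, while morphisms between shifts of $R$ stay the same. Then $p$ kills the tilting object $R$ but does not kill $X$. The altered category is still triangulated, because every diagram of vector spaces in the shape of an octahedron can be written with matrices of zeros and ones.

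The alteration is a categorical analogue of the connected sum of Gorenstein rings [AAM]. Using a rational function field as a source of Hochschild classes is an idea from [RV].

Modules are right modules, and gradings are by $\mathbb Z$.

## 2. Linear algebra

Let $K$ be a division ring. A *thickening* of $K$ is a ring $S$ with a central element $\varepsilon$ whose annihilator is $\varepsilon S$, together with an identification $S/\varepsilon S=K$. Examples are $K[\varepsilon]/(\varepsilon^2)$ and, for $K=\mathbb F_p$, the ring $\mathbb Z/p^2$. Any two derivations $\partial_1,\partial_2$ of $K$ define a thickening $K\oplus\varepsilon K$ with product
$$
(f+\varepsilon f')(g+\varepsilon g')=fg+\varepsilon(fg'+f'g+\partial_1f\,\partial_2g).\tag{2.1}
$$
Associativity follows from the Leibniz rule.

Write $\bar L=L/\varepsilon L$. For free $S$-modules there is an exact sequence
$$
0\to\operatorname{Hom}_K(\bar L,\bar L')\xrightarrow{\ \varepsilon\ }\operatorname{Hom}_S(L,L')\to\operatorname{Hom}_K(\bar L,\bar L')\to0 .
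$$
Projective $S$-modules are free, and a map of free modules is invertible if its reduction is. Call a map of free modules *split* if its image is a direct summand. Its kernel and cokernel are then free and commute with reduction.

A diagram of vector spaces, or of free $S$-modules, is *monomial* if its terms have bases with the following property: each arrow sends every basis vector to a basis vector or to zero, and sends no two to the same basis vector. A monomial diagram over $K$ has a *monomial lift* to $S$, given by the same matrices. In this lift every composite of arrows is split. Two composites are equal, or a composite is zero, exactly when this holds over $K$.

A *strip* is a diagram of vector spaces
$$
M_n\to N_n^+\to M_{n+1},\qquad M_n\to N_n^-\to M_{n+1}\qquad(n\in\mathbb Z)
$$
in which the two composites $M_n\to M_{n+1}$ agree, and the composites $N_n^+\to N_{n+1}^+$ and $N_n^-\to N_{n+1}^-$ vanish. Strips are the representations of the mesh category of $\mathbb ZA_3$. Their classification is classical; we prove the form we need.

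**Lemma 2.1.** *The following diagrams of $K$-vector spaces, of arbitrary dimension, are monomial:*

* *(a) three spaces joined in a line by two arrows, with any orientation;*
* *(b) complexes;*
* *(c) strips.*

*Proof.* In (a), each arrow determines a subspace of the middle term, either its image or its kernel. Choose a basis adapted to both subspaces, and then compatible bases of the outer terms. For (b), a complex is a sum of shifts of $K$ and of $K\xrightarrow{1}K$.

In a strip, all paths of length three vanish. Up to the relations, each vertex $v$ is the source of exactly one nonzero path $w_v$ of length two. These paths are $M_n\to M_{n+1}$ and $N_n^\pm\to N_{n+1}^\mp$. Let $v'$ be the target of $w_v$. The map $v\mapsto v'$ is bijective.

For a vector space $E$, let $P_v(E)$ be the strip with $E$ at the three or four vertices lying on paths from $v$ to $v'$, with identity maps between them, and with zero elsewhere. For every strip $W$,
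$$
\operatorname{Hom}(P_v(E),W)=\operatorname{Hom}_K(E,W_v),\qquad
\operatorname{Hom}(W,P_v(E))=\operatorname{Hom}_K(W_{v'},E).
$$
So $P_v(E)$ is an injective object. It is clearly monomial.

Choose a complement $E_v$ to $\ker w_v$ in each $W_v$, and consider the resulting map $\bigoplus_vP_v(E_v)\to W$. A nonzero subobject of the source contains a nonzero vector killed by all arrows. At $v'$ such vectors form the space $E_v$, on which our map is $w_v$. Hence the map is a monomorphism. Its source is also the product of the $P_v(E_v)$, so it is injective and splits off.

In the complementary summand, all paths of length two vanish. Decompose each of its terms into the sum of the images of incoming arrows and a complement. This splits the strip into diagrams of the shapes $N_n^+\leftarrow M_n\to N_n^-$ and $N_n^+\to M_{n+1}\leftarrow N_n^-$. Now apply (a). ∎

**Lemma 2.2.** *Let $L,L'$ be diagrams of free $S$-modules. Suppose that both are complexes with split differentials, or that both are monomial of shape $\bullet\to\bullet\to\bullet$. Then every morphism $\bar L\to\bar L'$ lifts to a morphism $L\to L'$.*

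*Proof.* In either case $L$ is a direct sum of finite intervals $S\xrightarrow1\cdots\xrightarrow1S$. A morphism from the interval $[i,j]$ to $L'$ is an element of $\ker(L'_i\to L'_{j+1})$, where a missing term is read as zero. This map is split, so its kernel commutes with reduction. ∎

We apply these notions to graded modules degree by degree.

## 3. Twisting a triangulated category

Let $\mathcal D$ be a triangulated category whose suspension $\Sigma$ is an automorphism. A *twisting datum* on $\mathcal D$ consists of an additive functor $V$ from $\mathcal D$ to graded $K$-vector spaces with $V\Sigma=[1]V$, and additive maps
$$
\iota\colon\operatorname{Hom}_K(VY,VY')\to\mathcal D(Y,Y'),
$$
defined on maps of degree zero, such that
$$
\iota(Vg\circ\varphi\circ Vf)=g\circ\iota(\varphi)\circ f,\qquad
V(\iota\varphi)=0,\qquad
\iota(\varphi[1])=\Sigma\iota(\varphi).
$$
The functor $V$ need not be cohomological, and $\iota$ need not be injective.

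Given a thickening $S$ of $K$, we define a category $\mathcal D^S$. An object is a pair $(Y,L)$, where $Y\in\mathcal D$ and $L$ is a graded free $S$-module with an identification $\bar L=VY$. We say that it *lies over* $Y$. A morphism $(Y,L)\to(Y',L')$ is a class $[f,u]$ of pairs $f\colon Y\to Y'$, $u\colon L\to L'$ with $\bar u=Vf$, under the relation
$$
[f+\iota\varphi,\ u]=[f,\ u+\varepsilon\varphi].\tag{3.1}
$$
The pairs $(\iota\varphi,-\varepsilon\varphi)$ form an ideal that is stable under shifts. Hence the componentwise operations make $\mathcal D^S$ an additive category, with suspension $\Sigma(Y,L)=(\Sigma Y,L[1])$.

For $m=[f,u]$, the map $Vm:=Vf$ is well defined. Relation (3.1) and the injectivity of $\varphi\mapsto\varepsilon\varphi$ give the following fact.

> $(*)$ For every lift $u$ of $Vm$ there is a unique $f$ with $m=[f,u]$.

Call a triangle in $\mathcal D^S$ *special* if it can be written as $([f,u],[g,v],[h,w])$, where $(f,g,h)$ is distinguished in $\mathcal D$, the maps $u,v,w$ are split, and
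$$
vu=0,\qquad wv=0,\qquad u[1]\,w=0.
$$
The homogeneous components of $u,v,w$ then form one long complex with split differentials. Call a triangle *distinguished* if it is isomorphic to a special one.

**Theorem 3.1.** *$\mathcal D^S$ is a triangulated category.*

*Proof.* Identity triangles are special, and special triangles are stable under rotation in both directions.

*Morphisms of triangles.* Take two special triangles, the second written with primes, and a commutative square $(a,b)$ between their first arrows. By Lemma 2.2, the pair $(Va,Vb)$ lifts to $(\alpha,\beta)$ with $\beta u=u'\alpha$. Write $a=[a_0,\alpha]$ and $b=[b_0,\beta]$. Uniqueness in $(*)$ gives $b_0f=f'a_0$. Complete this square to a morphism of triangles $(a_0,b_0,c_0)$ in $\mathcal D$.

Apply Lemma 2.2 to the two long complexes, and lift $(Va_0,Vb_0,Vc_0)$ to a chain map $(\alpha',\beta',\gamma')$. Then
$$
([a_0,\alpha'],[b_0,\beta'],[c_0,\gamma'])
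$$
is a morphism of triangles in $\mathcal D^S$. Subtracting its first two components from $(a,b)$ reduces us to the case $Va=Vb=0$.

In that case, repeat the first step with $\alpha=\beta=0$. The new map $Vc_0$ factors through a map $\operatorname{coker}Vg\to\ker Vh'$. Since $v$ and $w'$ are split, this lifts to a map $\operatorname{coker}v\to\ker w'$. We obtain a lift $\gamma$ of $Vc_0$ with $\gamma v=0$ and $w'\gamma=0$. The morphism $[c_0,\gamma]$ completes the square.

*Cones and octahedra.* Let $m_1,m_2$ be composable morphisms. By Lemma 2.1(a) and $(*)$, we can write $m_1=[f,u_1]$ and $m_2=[g,u_2]$ with $(u_1,u_2)$ monomial. Choose an octahedron on $(f,g)$ in $\mathcal D$. It consists of distinguished triangles
$$
\begin{aligned}
&Y_1\xrightarrow fY_2\xrightarrow iC_{12}\xrightarrow{i'}\Sigma Y_1,
&&Y_2\xrightarrow gY_3\xrightarrow jC_{23}\xrightarrow{j'}\Sigma Y_2,\\
&Y_1\xrightarrow{gf}Y_3\xrightarrow lC_{13}\xrightarrow{l'}\Sigma Y_1,
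&&C_{12}\xrightarrow aC_{13}\xrightarrow bC_{23}\xrightarrow{(\Sigma i)j'}\Sigma C_{12},
\end{aligned}
$$
with
$$
ai=lg,\qquad j'b=(\Sigma f)l',\qquad i'=l'a,\qquad j=bl.
$$
The first two equations describe consecutive commutative diamonds:
$$
\begin{array}{ccccccccc}
&&C_{12}&&&&C_{23}&&\\
&\nearrow&&\searrow&&\nearrow&&\searrow&\\
Y_2&&&&C_{13}&&&&\Sigma Y_2\\
&\searrow&&\nearrow&&\searrow&&\nearrow&\\
&&Y_3&&&&\Sigma Y_1&&
\end{array}
$$
Continue this diagram in both directions by applying $\Sigma^{\pm1}$, exchanging the top and bottom rows each time. The composites $ba$, $l'l$, $(\Sigma g)j'$ and $if$ vanish. So applying the degree zero part of $V$ gives a strip, and this strip records all homogeneous components of $V$ on the octahedron.

By Lemma 2.1(c), the strip has a monomial lift. This provides objects of $\mathcal D^S$ over the six vertices, and lifts of the eight arrows $f,g,i,l,a,b,l',j'$. Lift the remaining arrows $gf$, $l'a$, $bl$ and $(\Sigma i)j'$ by the corresponding composites.

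All these lifts are split, and all equalities and vanishings of composites persist. We therefore have an octahedron in $\mathcal D^S$ whose four triangles are special. By Lemma 2.2, its initial pair of morphisms is isomorphic to $(m_1,m_2)$, through isomorphisms of the form $[\mathrm{id},u]$.

In particular, every morphism lies in a distinguished triangle, so $\mathcal D^S$ is pretriangulated. Distinguished triangles on a given morphism are then unique up to isomorphism. Hence the octahedron just constructed proves the octahedral axiom. ∎

**Lemma 3.2.**

* *(a) Objects over the same $Y$ are isomorphic. Every distinguished triangle of $\mathcal D$ underlies a special triangle.*
* *(b) The set $\mathcal D^S((Y,L),(Y',L'))$ is in bijection with $\mathcal D(Y,Y')$. If all the data are linear over a field $k$, the bijection can be chosen $k$-linear. If $\iota$ vanishes on $\operatorname{Hom}_K(VY,VY')$, then $[f,u]\mapsto f$ is an isomorphism.*
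* *(c) If $\mathcal D$ is idempotent complete, so is $\mathcal D^S$.*
* *(d) The objects over the two halves of a bounded weight structure, or of a bounded t-structure, form such a structure on $\mathcal D^S$.*
* *(e) If $\mathcal D$ has coproducts and $V$ preserves them, then $\mathcal D^S$ has componentwise coproducts.*

*Proof.* For (a), lift the identity of $VY$, and use Lemma 2.1(b). For (b), choose a section $\ell$ of the reduction map, linear in the $k$-linear case. By $(*)$, the map $f\mapsto[f,\ell(Vf)]$ is bijective.

The morphisms $\iota\varphi$ form a square-zero ideal of $\mathcal D$, and the morphisms $[\iota\varphi,0]$ form one of $\mathcal D^S$. The two quotient categories are equivalent. Idempotents, their splittings and retractions lift along square-zero ideals. This proves (c), and also the closure under retracts required in (d). Orthogonality in (d) follows from (b), and the decomposition triangles come from (a).

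For (e), a family $[f_i,u_i]$ with a common target defines a morphism from the componentwise coproduct. Suppose that a morphism $m$ vanishes on every summand. Then $Vm=0$, so $m=[f,0]$ for some $f$. By $(*)$, this $f$ vanishes on every summand, so $m=0$. ∎

## 4. A twisting datum from the Bockstein map

Let $R$ be a thickening of $K$, with central element $x$. For a complex $Y$ of free $R$-modules, put $HY=H^*(Y/xY)$. The Bockstein map $\beta\colon HY\to HY$ has degree one, and is given by $\beta[\bar y]=[\bar w]$ whenever $dy=xw$. Define
$$
VY=\operatorname{im}\beta\subseteq HY .
$$
This is an additive functor on the homotopy category $K(\operatorname{Free}R)$. It commutes with shifts and coproducts.

A graded map $\psi\colon HY\to HY'$ is induced by a chain map $\bar Y\to\bar Y'$, which is unique up to homotopy. Multiplying that chain map by $x$ gives a well-defined homotopy class $\theta(\psi)\colon Y\to Y'$. The map $\theta$ is additive, commutes with shifts, and satisfies
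$$
\theta(Hg\circ\psi\circ Hf)=g\,\theta(\psi)\,f .
$$

For every $\chi\colon HY\to HY'$ of degree $-1$, we have
$$
\theta(\beta\chi+\chi\beta)=0.\tag{4.1}
$$
To see this, represent $\chi$ by a map $\bar Y\to\bar Y'$ whose composites with both differentials vanish. Lift it to an $R$-linear map $h$. Then $dh+hd=x\psi$ for a chain map $\psi$. Evaluating on $y$ with $dy=xw$ shows that $\psi$ induces $\beta\chi+\chi\beta$.

For $\varphi\colon VY\to VY'$, choose an extension $\psi\colon HY\to VY'\subseteq HY'$ and set $\iota(\varphi)=\theta(\psi)$.

**Lemma 4.1.** *This defines a twisting datum on $K(\operatorname{Free}R)$. For every $\varphi$ and every $n$, the class $\iota(\varphi)$ has a representative that vanishes in degree $n$.*

*Proof.* The difference of two extensions is a map $HY/VY\to\operatorname{im}\beta$. It can be written as $\beta\chi$ with $\chi\beta=0$, so $\theta$ kills it by (4.1). Thus $\iota$ is well defined.

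The map $Hg\circ\psi\circ Hf$ is a permitted extension of $Vg\circ\varphi\circ Vf$, which gives the first axiom. Compatibility with shifts is clear. Also $V(\iota\varphi)=0$, because $\iota\varphi$ is represented by a multiple of $x$.

Finally, write the degree $n$ component of $\psi$ as $\beta\chi$ with $\chi\colon H^nY\to H^{n-1}Y'$. By (4.1) we may replace this component by $-\chi\beta$, which is supported in degree $n-1$. The resulting graded map is induced by a chain map that vanishes in degree $n$. ∎

**Proof of Theorem C.** Take $R=S=\mathbb Z/p^2$ and $x=\varepsilon=p$. Let $P=(R,0)$ in $K^b(\operatorname{proj}R)^S$. The cone of $p\cdot\mathrm{id}_P$ lies over the complex $X=(R\xrightarrow pR)$ in degrees $-1,0$, and $VX=\mathbb F_p$.

The null-homotopic endomorphisms of $X$ are the pairs $(ph,ph)$. Hence $p\cdot\mathrm{id}_X=0$ in the homotopy category, while $\iota(1)=(0,p)\ne0$. In the twisted category, $p$ times the identity of the cone is $[0,\varepsilon]=[\iota(1),0]$. This is nonzero by $(*)$. ∎

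**Transfer to other rings.** Let $q\colon\Lambda\to M_m(R)$ be a ring homomorphism, and let $\rho\colon M_m(R)\to\Lambda$ be a $\Lambda$-bimodule map with $q\rho=0$. The functor $\pi=-\otimes_\Lambda R^m$ takes projective $\Lambda$-modules to free $R$-modules.

On maps between free modules, $\pi$ applies $q$ to each matrix entry. Applying $\rho$ to each $m\times m$ block gives additive maps
$$
\rho\colon\operatorname{Hom}_R(\pi P,\pi P')\to\operatorname{Hom}_\Lambda(P,P')
$$
with $\rho(\pi g\circ h\circ\pi f)=g\,\rho(h)\,f$ and $\pi\rho=0$. The first identity shows that these maps extend to summands of free modules, and that they preserve chain maps and homotopies.

Therefore $(V\pi,\rho\iota)$ is a twisting datum on $K(\operatorname{Proj}\Lambda)$. We again denote it by $(V,\iota)$. The last assertion of Lemma 4.1 remains true for it.

## 5. Proof of Theorem A

### 5.1. The ring

Fix a thickening $S$ of $K$, a subring $B\subseteq M_n(K)$, and a $B$-subbimodule $U\subseteq M_n(K)$. Put $F=M_n(K)/U$ and
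$$
\widetilde B=\{u\in M_n(S):\bar u\in B\}/\varepsilon U .
$$
This is a square-zero extension of $B$ by $F$. Call $(S,B,U)$ *obstructed* if $\widetilde B\to B$ has no ring section. The simplest obstructed triple is $(\mathbb Z/p^2,\mathbb F_p,0)$.

Let $R=K[x]/(x^2)$, and define
$$
A=\begin{pmatrix}B&0\\ Bx&B\end{pmatrix}\subseteq M_{2n}(R),\qquad
J=M_{2n}(R)/M_2(U\oplus Ux)=M_2(F\oplus Fx).
$$
Then $J$ is an $A$-bimodule. Let $\Gamma=A\oplus J$ be the trivial extension, in which $J^2=0$, and put
$$
\Lambda=\begin{pmatrix}\Gamma&J\\ \Gamma&\Gamma\end{pmatrix}\Big/\begin{pmatrix}0&0\\ J&J\end{pmatrix}
=\begin{pmatrix}\Gamma&J\\ A&A\end{pmatrix}.
$$
The passage from $\Gamma$ to $\Lambda$ serves only to make the global dimension finite.

Let $q\colon\Lambda\to A\subseteq M_{2n}(R)$ take the upper left entry modulo $J$. Let $\rho\colon M_{2n}(R)\to J\subseteq\Lambda$ be the quotient map, placed in the upper left corner. Then $q$ is a ring homomorphism, $\rho$ is a bimodule map, and $q\rho=0$. By §§3–4 we obtain a triangulated category
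$$
\mathcal T=K^b(\operatorname{proj}\Lambda)^S .
$$

**Lemma 5.1.** *If $B$ has finite global dimension, so does $\Lambda$.*

*Proof.* The triangular matrix ring $A$ has finite global dimension. Let $e\in\Lambda$ be the lower right idempotent. Then $e\Lambda e=A$, the left $A$-module $e\Lambda$ is free, and
$$
\Lambda e\otimes_Ae\Lambda\cong\Lambda e\Lambda,\qquad\Lambda/\Lambda e\Lambda=A .
$$
The functor $-\otimes_Ae\Lambda$ is exact and preserves projectives. So its values, including $\Lambda e\Lambda$, have bounded projective dimension. It follows that all $\Lambda/\Lambda e\Lambda$-modules have bounded projective dimension over $\Lambda$. For any $\Lambda$-module $M$, the kernel and cokernel of $Me\otimes_Ae\Lambda\to M$ are modules of this kind. ∎

**Proposition 5.2.** *Suppose that $(S,B,U)$ is obstructed, that $B$ has finite global dimension, and that $\Lambda$ is artinian. Then $\mathcal T$ is idempotent complete and satisfies (1)–(5) of Theorem A.*

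The proof occupies §§5.2–5.4.

### 5.2. Properties (1) and (5)

We have $K^b(\operatorname{proj}\Lambda)\simeq D^b(\operatorname{mod}\Lambda)$. By Lemma 3.2, the category $\mathcal T$ is idempotent complete, and it inherits the standard t-structure and the standard weight structure [Sch, Prop. 4.6].

Let $Y'\to N$ be a projective resolution. A map $Y\to\Sigma^iY'$ in $K^b(\operatorname{proj}\Lambda)$ vanishes if its composite to $\Sigma^iN$ does. By Lemma 4.1, every map $\iota\varphi\colon Y\to\Sigma^iY'$ has a representative vanishing in degree $-i$, and is therefore zero. Lemma 3.2(b) now identifies the two hearts and the groups $\mathcal T(M,\Sigma^iN)$. This proves (1). Since the weight structure is bounded, $\operatorname{proj}\Lambda$ generates $\mathcal T$ under shifts and cones.

Regard $D(\Lambda)$ as the homotopy category of K-projective complexes of projectives. Then $D(\Lambda)^S$ has coproducts by Lemma 3.2(e). Since $V\Lambda=0$, we have
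$$
\operatorname{Hom}(\Lambda,\Sigma^i(Y,L))=H^i(Y).
$$
So $\Lambda$ is a compact generator. The compact objects form the thick subcategory generated by $\Lambda$ [Nee], which is equivalent to $\mathcal T$. This proves (5).

### 5.3. The obstruction

Let $e_1,e_2$ be the two diagonal idempotents of $A$, placed in the upper left corner of $\Lambda$. Put $P=e_1\Lambda$ and $Q=e_2\Lambda$. Left multiplication by $\left(\begin{smallmatrix}0&0\\x&0\end{smallmatrix}\right)\in A$ gives a map $d\colon P\to Q$. The ring $B$ acts on $P$ and $Q$ through the diagonal of $A$, and this action commutes with $d$.

Let $X$ be the complex $P\xrightarrow dQ$ in degrees $-1,0$. Then $\pi X=(R^n\xrightarrow xR^n)$, so $VX=K^n$, placed in degree zero. Also $VP=VQ=0$. With $\widetilde X=(X,S^n)$, we get a special triangle
$$
P\xrightarrow dQ\to\widetilde X\to\Sigma P.\tag{5.1}
$$
Call an endomorphism $\gamma$ of its third term a *fill-in* for $b\in B$ if $(b,b,\gamma)$ is an endomorphism of the triangle.

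**Lemma 5.3.** *The ring of pairs $(b,\gamma)$, where $\gamma$ is a fill-in for $b$ in $\mathcal T$, is isomorphic to $\widetilde B$ as a ring over $B$.*

*Proof.* We have
$$
\operatorname{Hom}_\Lambda(Q,P)=F\oplus Fx,\qquad
\operatorname{End}P=\operatorname{End}Q=B\oplus F\oplus Fx .
$$
For $h=f+f'x\colon Q\to P$, both $hd$ and $dh$ equal $fx$. So the null-homotopic endomorphisms of $X$ are the pairs $(fx,fx)$ with $f\in F$. For $\varphi\in M_n(K)$ we have $\iota\varphi=(0,(\varphi+U)x)$. Consequently
$$
\iota\varphi=0\iff\varphi\in U.\tag{5.2}
$$

In $K^b(\operatorname{proj}\Lambda)$, a chain map is a fill-in for $b$ exactly when it has the form $(b+h'd,\ b+dh)$. Up to homotopy, these are the maps $(b,b)+\iota\varphi$.

Since $VP=VQ=0$, a morphism $[\gamma,u]$ is a fill-in in $\mathcal T$ exactly when $\gamma$ is one in $K^b(\operatorname{proj}\Lambda)$. By (3.1), the fill-ins for $b$ in $\mathcal T$ are therefore the morphisms
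$$
[(b,b),u],\qquad u\in M_n(S),\quad\bar u=b .
$$
By (5.2), two of them agree exactly when their second components differ by an element of $\varepsilon U$. Addition and composition are componentwise, so the lemma follows. ∎

The triple $(S,B,U)$ is obstructed, and any distinguished triangle on $d$ is isomorphic to (5.1) by an isomorphism that fixes $P$ and $Q$. This gives the following.

> $(\dagger)$ For no distinguished triangle $P\xrightarrow dQ\to Z\to\Sigma P$ in $\mathcal T$ is there a ring homomorphism $B\to\operatorname{End}(Z)$ that sends each $b$ to a fill-in for $b$.

### 5.4. Properties (2), (3) and (4)

*Property (3).* Suppose that $\Phi\colon K^b(\operatorname{proj}\Lambda)\to\mathcal T$ is exact and restricts to the inclusion on $\operatorname{proj}\Lambda$. Then $b\mapsto\Phi(b,b)\in\operatorname{End}(\Phi X)$ contradicts $(\dagger)$.

*Property (2).* Suppose that $\Psi\colon\mathcal T\to K(\operatorname{proj}\Lambda)$ is exact and restricts to the inclusion. It is bijective on $\operatorname{Hom}(P',\Sigma^iP'')$ for all projectives $P',P''$ and all $i$, since both sides vanish for $i\ne0$. The projectives generate $\mathcal T$. By the five lemma, $\Psi$ is an equivalence onto $K^b(\operatorname{proj}\Lambda)$. Its quasi-inverse contradicts (3).

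A strong weight complex functor would be such a $\Psi$. Indeed, the weak functor restricts to the inclusion on the heart. The quotient $K\to K_{\rm weak}$ has square-zero kernel [Bon, §3.1], so it reflects isomorphisms, and it does not change maps between complexes concentrated in degree zero. Schnürer's sign convention makes no difference, because negating all differentials is an exact equivalence $K\simeq K^{\rm anti}$ that fixes the heart [Sch, §2.4].

*Property (4).* Suppose that $(\widetilde{\mathcal T},s,\alpha)$ is a filtered triangulated category over $\mathcal T$. We use only Beilinson's original axioms [Sch, Def. 6.1]. They give
$$
\operatorname{Hom}(sQ,P)=0,\qquad
\operatorname{Hom}(\Sigma P,sQ)\cong\operatorname{Hom}(\Sigma P,Q)=0 .
$$
Form a distinguished triangle
$$
P\xrightarrow{\alpha d}sQ\to C\xrightarrow{r}\Sigma P .
$$
Each pair $(b,s(b))$ has a fill-in $\gamma_b\colon C\to C$. We claim that it is unique. The difference of two fill-ins has the form $gr$ with $rgr=0$. The first vanishing above gives $rg=0$, and the second then gives $g=0$.

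Thus $b\mapsto\gamma_b$ is a ring homomorphism. There is an exact functor $\omega\colon\widetilde{\mathcal T}\to\mathcal T$ that restricts to the identity on $\mathcal T$ and inverts $\alpha$ [Sch, Prop. 6.6]. Applying it contradicts $(\dagger)$.

Now suppose that $\mathcal T$ is a full triangulated subcategory of the homotopy category of a stable ∞-category $\mathcal C$. View $d$ as an object of the homotopy category of $\operatorname{Fun}(\Delta^1,\mathcal C)$. Its endomorphism ring surjects onto the ring of commutative squares from $d$ to $d$ in $\mathcal T$. The kernel is a quotient of $\mathcal T(\Sigma P,Q)=0$. So $B$ acts on this object, and the additive cofibre functor contradicts $(\dagger)$.

This completes the proof of Proposition 5.2. ∎

### 5.5. A finite-dimensional obstructed triple

Let $k$ be any field and $K=k(y_1,y_2)$. Let $S$ be the thickening (2.1) for the derivations $\partial_i=\partial/\partial y_i$. It is a $k$-algebra, in which any lifts of $f,g\in K$ have commutator $\varepsilon\{f,g\}$, where
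$$
\{f,g\}=\partial_1f\,\partial_2g-\partial_1g\,\partial_2f .
$$

Let $B\subseteq M_3(K)$ consist of the lower triangular matrices whose $(i,j)$ entry is a polynomial of degree at most $i-j$. This is the Beilinson algebra of $\mathbb P^2$. It is finite-dimensional and directed, so it has finite global dimension.

Choose a $k$-linear map $\lambda\colon K\to k$ with $\lambda(1)=1$. Let $U$ consist of the matrices $c\in M_3(K)$ such that
$$
\lambda(c_{ij}g)=0\quad\text{for all }i,j\text{ and all polynomials }g\text{ of degree}\le3-i+j .
$$
This subspace has finite codimension. It is a $B$-subbimodule, because
$$
(i-l)+(3-i+j)=3-l+j,\qquad(l-j)+(3-i+j)=3-i+l .
$$

**Lemma 5.4.** *The triple $(S,B,U)$ is obstructed.*

*Proof.* Put $y_0=1$, and let $E_{ij}$ denote the matrix units. For $i,j\in\{0,1,2\}$, the relations
$$
(y_iE_{32})(y_jE_{21})=(y_jE_{32})(y_iE_{21})
$$
hold in $B$. Suppose that a section exists. Represent its values on these elements by $y_iE_{21}+\varepsilon\alpha_i$ and $y_iE_{32}+\varepsilon\beta_i$, with $\alpha_i,\beta_i\in M_3(K)$. Put $\delta_i=(\alpha_i)_{21}-(\beta_i)_{32}$.

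The two lifted products differ by an element of $\varepsilon U$. The $(3,1)$ entry of their difference is $\varepsilon r_{ij}$, where
$$
r_{ij}=\{y_i,y_j\}+y_i\delta_j-y_j\delta_i .
$$
By the definition of $U$, we have $\lambda(y_lr_{ij})=0$ for $l=0,1,2$. But the terms containing $\delta$ cancel in the cyclic sum, so
$$
y_0r_{12}+y_1r_{20}+y_2r_{01}=\{y_1,y_2\}=1 .
$$
This contradicts $\lambda(1)=1$. ∎

Since $B$ and $F$ are finite-dimensional over $k$, so is $\Lambda$. By Lemma 3.2(b), the category $\mathcal T$ is $k$-linear and Hom-finite. Lemma 5.1 and Proposition 5.2 now prove **Theorem A**. ∎

## 6. Higher octahedral axioms

An *$n$-triangle* is a diagram that records a chain $Y_1\to\dots\to Y_n$, called its base, together with cones of all its composites and the maps between these cones. A triangulation of order $N$ specifies distinguished $n$-triangles for $n\le N$, subject to three kinds of axioms [Bal, §5]:

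* Distinguished $n$-triangles are stable under isomorphisms, faces, degeneracies and the rotation symmetries.
* Every chain is the base of a distinguished $n$-triangle.
* Every morphism between the bases of distinguished $n$-triangles extends to the $n$-triangles.

Homotopy categories of complexes carry triangulations of infinite order, and these are preserved by extension of scalars [Kün, Mal, GS].

### 6.1. Proof of Theorem B(1)

We use a thickening that splits over every finitely generated subalgebra but does not split globally. For a different use of uncountable filtered colimits in this subject, see [Zha].

*The thickening.* Let $I=I_1\sqcup I_2$, with $I_1$ countably infinite and $I_2$ uncountable. Consider the skew polynomial ring over $\mathbb Q$ in variables $a_i,b_i$ for $i\in I$, where $a_ib_i=-b_ia_i$ and variables with different indices commute. This ring is a domain. Invert all nonzero polynomials in the central elements $a_i^2,b_i^2$, and call the result $K$. It is an algebra over $k=\mathbb Q(a_i^2,b_i^2:i\in I)$.

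For finite $E\subset I$, let $K_E$ be the $k$-subalgebra generated by the $a_i,b_i$ with $i\in E$. It is a domain and a tensor product of quaternion algebras, hence a finite-dimensional central division algebra. So $K$ is a division ring.

Let $S$ be the thickening (2.1) for the derivations $\partial_r=\sum_{i\in I_r}[b_i,-]$, where $r=1,2$. These sums are finite on each element. They preserve every $K_E$, so $S_E=K_E\oplus\varepsilon K_E$ is a subalgebra of $S$.

Suppose that $f\mapsto f+\varepsilon\gamma(f)$ is a ring section of $S\to K$. For $i\in I_1$ and $j\in I_2$, the images of $a_i$ and $a_j$ commute. This means that
$$
[a_i,\gamma(a_j)]+[\gamma(a_i),a_j]+4b_ia_ib_ja_j=0 .
$$
Each element of $K$ lies in some $K_E$. Since $I_1$ is countable and $I_2$ is not, there is $j\in I_2$ such that $a_j$ commutes with $\gamma(a_i)$ for all $i\in I_1$. Since $I_1$ is infinite, there is then $i\in I_1$ such that $a_i$ commutes with $\gamma(a_j)$. This contradicts the displayed equation.

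So $(S,K,0)$ is obstructed, with $n=1$. The ring $\Lambda$ of §5.1 has the form $\Lambda_0\otimes_kK$ with $\Lambda_0$ finite-dimensional, and is therefore artinian. Proposition 5.2 applies. It remains to construct a triangulation of infinite order on $\mathcal T$.

*Local models.* Put $\mathcal D_E=K^b(\operatorname{proj}(\Lambda_0\otimes_kK_E))$. The twisting data on these categories commute with extension of scalars. Since $K_E$ is separable over $k$, there is a $k$-algebra section $\sigma\colon K_E\to S_E$. It defines a functor
$$
G_\sigma\colon\mathcal D_E\to\mathcal T,\qquad
Y\mapsto(Y\otimes_{K_E}K,\ VY\otimes_\sigma S),\qquad
f\mapsto[f\otimes1,\ Vf\otimes1].
$$
These functors have three properties.

(i) *$G_\sigma$ commutes with $\Sigma$, is exact, and is faithful.* It takes distinguished triangles to special ones, since linear maps over $K_E$ are split. Faithfulness follows from $(*)$ and the faithfulness of extension of scalars.

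(ii) *If $E\subseteq E'$ and $\sigma'$ is any section over $E'$, then $G_\sigma\cong G_{\sigma'}\circ(-\otimes_{K_E}K_{E'})$, compatibly with $\Sigma$.* The maps $\sigma$ and $\sigma'|_{K_E}$ differ by a derivation $K_E\to K_{E'}$, which is inner by separability. So they are conjugate by a unit $1+\varepsilon c$ of $S_{E'}$. Multiplication by this unit gives the isomorphism. The same argument shows that $\sigma$ extends to a section over $E'$.

(iii) *Every object of $\mathcal T$ is isomorphic to some $G_\sigma Y$. Every morphism $G_\sigma Y\to G_\sigma Y'$ comes from $\mathcal D_{E'}$ under $G_{\sigma'}$, provided that $E'$ is large enough and $\sigma'$ extends $\sigma$.* The first claim holds because a bounded complex of finitely generated projectives is described by finitely many matrix entries. For the second, write the morphism as $[f,u]$. Choose $E'$ so that $f$ is defined over $K_{E'}$ and $u$ over $S_{E'}$. Then $u=\sigma'(Vf)+\varepsilon\varphi$ with $\varphi$ defined over $K_{E'}$, and
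$$
[f,u]=G_{\sigma'}(f+\iota\varphi).
$$

*The higher triangles.* Declare an $n$-triangle in $\mathcal T$ distinguished if it is isomorphic to the image of a distinguished one under some $G_\sigma$. The stability axioms are inherited from the categories $\mathcal D_E$.

By (ii) and (iii), every finite chain comes from one $\mathcal D_E$, up to isomorphism. This gives the existence axiom. By (ii), any two distinguished $n$-triangles come from a common $\mathcal D_E$. After enlarging $E$, a morphism between their bases also comes from $\mathcal D_E$, by (iii) and faithfulness. It extends there, which gives the extension axiom. Since the $G_\sigma$ are exact, the distinguished 2-triangles are those of $\mathcal T$. ∎

### 6.2. Proof of Theorem B(2)

Take $K=k(y_1,y_2)$ and $S$ as in §5.5. Put $R=K[x]/(x^2)$, and consider the triangulated category $K^b(\operatorname{proj}R)^S$.

A commutative square of finitely generated free $R$-modules induces a chain map $c$ between the two-term cones. We claim that every fill-in of this square in the twisted category is $[c,u]$ for a unique lift $u$ of $Vc$.

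Every map of such modules is a sum of copies of $0\to R$, $R\to0$, $R\xrightarrow1R$ and $R\xrightarrow xR$. Among these, a nonzero fill-in of the zero square in $K^b(\operatorname{proj}R)$ occurs only from the last map to itself. There the fill-ins are the distinct classes $\iota\varphi=(0,\varphi x)$ for $\varphi\in K$, as in Lemma 5.3. The functor $V$ vanishes on the other three cones. The claim now follows from (3.1).

Let $M$ be free on $g_1,g_2,h_1,h_2$, and put
$$
g_1'=g_1-x(h_1+h_2),\qquad g_2'=g_2-x(h_1+y_1h_2).
$$
Let $Y_1\to\dots\to Y_6$ be the following chain of free modules, with the natural maps:
$$
\langle g_1\rangle\to\langle g_1,g_2\rangle\to\langle g_1,g_2,h_1\rangle\to M/\langle g_2'\rangle\to M/\langle g_1',g_2'\rangle\to M/\langle g_1',g_2',h_2\rangle .
$$
Write $V_{ij}$ for $V$ of the cone of $Y_i\to Y_j$. Computing the Bockstein maps gives
$$
V_{15}=K(h_1+h_2),\quad V_{24}=K(h_1+y_1h_2),\quad V_{35}=Kh_2,\quad V_{26}=Kh_1 .
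$$
In these bases, the maps $V_{15}\to V_{35}$, $V_{15}\to V_{26}$ and $V_{24}\to V_{26}$ are $1$, and the map $V_{24}\to V_{35}$ is $y_1$.

Suppose that the triangulation extends to order 6. A distinguished 6-triangle on our chain contains fill-ins between these four cones. By the claim, they determine units of $S$ lifting $1,1,1,y_1$.

Multiplication by $y_2$ is an endomorphism of the chain, so it extends to the 6-triangle. By the claim, this gives a lift of $y_2$ at each of the four cones. Uniqueness in the claim shows that the four units intertwine these lifts. Going around the cycle of four maps, we find a lift of $y_1$ that commutes with a lift of $y_2$. But any two such lifts have commutator $\varepsilon\neq0$. ∎

The example in Theorem B(1) is not Hom-finite over a field. I do not know whether a category as in Theorem A can also have a triangulation of infinite order.
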